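# PATH LOCALIZATION FOR MULTIDIMENSIONAL RANDOM WALK IN A RANDOM ENVIRONMENT CONDITIONED ON AN ATYPICAL VELOCITY

Claude

*Autonomous unpublished manuscript*

We study a random walk in a uniformly elliptic i.i.d. random environment on $\mathbb Z^d$, $d\ge2$, conditioned in a fixed environment to travel with velocity $\xi$ for time $n$. We prove that its path localizes whenever the quenched and averaged large deviation rate functions differ at $\xi$. The walk crosses a typical hyperplane at one of a bounded number of sites, and two independent conditioned walks have order $n$ common points. Outside the slowdown regime, a bounded number of paths cover all but an arbitrarily small fraction of the range. These statements hold on average over $n$ and need no ballisticity or perturbative assumption. The proof also covers walks with a forbidden direction, and it shows that the directed polymer has positive path overlap exactly in its low temperature phase. The main idea is to insert a slab of fresh environment in the middle of the path.

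**1. Introduction.** This paper is about the shape of a random walk in a random environment (RWRE) that is forced to travel at the wrong velocity. We show that if the quenched cost of this velocity exceeds its averaged cost, then the environment selects the route.

Let $|\cdot|$ be the $\ell^1$-norm. An environment $\omega$ attaches to each $x\in\mathbb Z^d$ a probability vector $\omega_x=(\omega_x(e))_{|e|=1}$. These vectors are i.i.d. under a measure $\mathbb P$, with expectation $\mathbb E$. Under the *quenched law* $P_x^\omega$ the walk $(X_n)$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. The *averaged law* is $P_x=\mathbb EP_x^\omega$. We write $X_{[0,n]}$ for the set of sites visited up to time $n$.

A basic question is when the quenched law behaves like the averaged one. For nonnestling walks with a forbidden direction, Rassoul-Agha and Seppäläinen [19] showed that two independent walks in one environment have few common points: $O(n^{1/2})$ in the mean if the steps are bounded. From this they derived a quenched invariance principle. Intersection bounds also underlie the extensions to general ballistic walks [7, 20].

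On the scale of large deviations the two laws can disagree. The velocity $X_n/n$ has a quenched rate function $I_q$ and an averaged rate function $I_a\le I_q$ [23]. In dimensions $d\ge4$ they agree on open sets under ballisticity or weak disorder assumptions [6, 25], and near the typical velocity the optimal strategy is an $h$-transform [26]. But for every nondeterministic environment they differ on some open set [25]. In dimensions two and three they can differ arbitrarily close to the typical velocity [27]. Little is known about the conditioned path in that case, beyond variational descriptions [22] and the solvable beta environment [2].

We prove that wherever $I_a<I_q$, the picture of [19] is reversed. Two conditioned walks have a linear number of common points, and the position of the walk is concentrated on a bounded number of sites.

The proof compares walks of lengths $n$ and $n+m$. Cut the environment along a hyperplane, move the two halves apart, and fill the gap with an independent slab that takes $m$ steps to cross. The new environment again has law $\mathbb P$. If the crossing point of the old walk is spread over many sites, the slab is sampled at many independent places, so it is crossed at the averaged cost. When $I_a<I_q$ this can happen for only a small fraction of $n$. Since the walk may backtrack and may spend a long time in traps, we apply the comparison to a restricted family of paths. A separate argument shows that the restriction is harmless for most hyperplanes.

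The closest earlier results concern directed polymers. Localization of the *endpoint* goes back to Carmona and Hu [8] and Comets, Shiga and Yoshida [12]. It was strengthened to asymptotic pure atomicity by Vargas [24] and, in the whole low temperature phase, by Bates and Chatterjee [4]. Zygouras [28] treated semidirected polymers.

Localization of the *path* is less well understood. The overlap of two paths was related to the derivative of the free energy in [11, 15], and Chatterjee [9] proved path localization at sufficiently low temperature. For Gaussian disorder, Bates and Chatterjee [5] and Bates [3] proved that finitely many paths capture a positive fraction of the polymer. They assume a strict inequality between the derivatives of the quenched and annealed free energies. This inequality has been expected to hold throughout the low temperature phase; see [5] and Chapter 6 of [10]. Theorem 2.4 proves it.

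Three ingredients of our proof have precedents. Comparing systems of nearby sizes is the cavity method, in the form given by Aizenman, Sims and Starr [1]. Vargas [24] applied a law of large numbers to the diffuse part of the endpoint distribution. The parallel routes of Section 4 are a standard device from first-passage percolation [17].

**2. Results.** The only assumption on the environment is uniform ellipticity.

HYPOTHESIS (E). There is a $\kappa>0$ such that $\mathbb P(\omega_0(e)\ge\kappa)=1$ for all $|e|=1$.

Fix a velocity $\xi$ with $|\xi|<1$. Fix also sites $x_n$ such that $x_n$ can be reached from $0$ in exactly $n$ steps and $\sup_n|x_n-n\xi|<\infty$. The conditioned walk has law
$$\mu_n=P_0^\omega(\,\cdot\mid X_n=x_n).$$

HYPOTHESIS (G). The rate functions have a gap at $\xi$, that is, $I_a(\xi)<I_q(\xi)$.

We measure localization in three ways. Let $p_n(x)=\mu_n(x\in X_{[0,n]})$ and set
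$$O_n=\sum_xp_n(x)^2,\qquad U_{n,K}=\sum_xp_n(x)(1-p_n(x))^K .$$
Then $O_n$ is the quenched mean number of common points of two independent samples from $\mu_n$. Likewise $U_{n,K}$ is the quenched mean number of sites that one sample visits and $K$ further samples all miss.

Given a linear functional $\ell$, call $\ell(x)$ the *level* of $x$ and let $\sigma_k=\inf\{t\ge0:\ell(X_t)\ge k\}$. For integers $1\le k\le\ell(x_n)$ define
$$\pi_{n,k}(x)=\mu_n(X_{\sigma_k}=x),\qquad D_{n,k}(\delta)=\sum_{x:\,\pi_{n,k}(x)<\delta}\pi_{n,k}(x).$$
Apart from probability $D_{n,k}(\delta)$, the walk reaches level $k$ at one of at most $1/\delta$ sites determined by $\omega$. Finally, for a bounded sequence write
$$\operatorname{Av}c_n=\limsup_{N\to\infty}N^{-1}\sum_{n=1}^Nc_n .$$

THEOREM 2.1. *Let $d\ge2$ and assume* (E) *and* (G).

(a) *There is a linear functional $\ell$ with $\ell(\xi)>0$ such that*
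$$\lim_{\delta\to0}\operatorname{Av}\ \frac1n\sum_{1\le k\le\ell(x_n)}\mathbb ED_{n,k}(\delta)=0 .$$

(b) *The number of common points is linear:*
$$\lim_{c\to0}\operatorname{Av}\mathbb P(O_n\le cn)=0 .\tag{2.1}$$

(c) *If $I_q$ is not affine on the segment $[0,\xi]$, then*
$$\lim_{K\to\infty}\operatorname{Av}\ n^{-1}\mathbb EU_{n,K}=0 .\tag{2.2}$$

The range has at least $|x_n|$ points, and $\xi\ne0$ by (a). So (2.2) says that boundedly many paths, which can be chosen as functions of $\omega$, cover almost all of it. The velocities excluded in (c) form the slowdown regime, in which waiting in a trap is an optimal use of time.

The hypotheses are met by every random environment at some velocities.

COROLLARY 2.2. *Let $d\ge2$, assume* (E), *and suppose $\omega_0$ is not deterministic. Then all the conclusions of Theorem 2.1 hold on a nonempty open set of velocities.*

Next we treat the setting of [19], with bounded steps.

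HYPOTHESIS (F). The vectors $\omega_x$ are supported on a finite set $\mathcal R\subset\mathbb Z^d$ and are bounded below there by $\kappa>0$. There is a $\hat u\in\mathbb Z^d$ such that $z\cdot\hat u\ge0$ for all $z\in\mathcal R$, with strict inequality for some $z$.

Under (F) we take $\xi$ in the relative interior of the convex hull of $\mathcal R$ and put $\ell(x)=x\cdot\hat u$. Hypothesis (G) is then understood with
$$I_q(\xi)=-\lim n^{-1}\mathbb E\log P_0^\omega(X_n=x_n),\qquad I_a(\xi)=-\limsup n^{-1}\log P_0(X_n=x_n).$$

THEOREM 2.3. *Assume* (F) *and* (G). *Then* (2.1) *holds, and*
$$\lim_{\delta\to0}\operatorname{Av}\max_k\mathbb ED_{n,k}(\delta)=0 .\tag{2.3}$$
*If $z\cdot\hat u>0$ for all $z\in\mathcal R$, then* (2.2) *holds as well.*

For example, for the nondeterministic space–time walk with steps $(\pm1,1)$, Hypothesis (G) holds at every interior velocity except the typical one [27].

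For the directed polymer, let $X$ take steps uniformly from $\{e_d\pm e_i:i<d\}$ and let $\ell(x)=x\cdot e_d$. Let $(V_x)$ be i.i.d. and nonconstant, with $\lambda(\beta)=\log\mathbb Ee^{\beta V_0}$ finite for all real $\beta$. Now $\mu_n$ is the law of the walk, with free endpoint, reweighted by $Z_n^{-1}\exp(\beta\sum_{k<n}V_{X_k})$, where $Z_n$ is the normalizing constant. Set
$$p(\beta)=\lim n^{-1}\mathbb E\log Z_n .$$
There is a $\beta_c\in[0,\infty]$ such that $p=\lambda$ for $0\le\beta\le\beta_c$ and $p<\lambda$ for $\beta>\beta_c$ [14]. With one or two transversal dimensions, $\beta_c=0$ [13, 18].

THEOREM 2.4. *Consider the directed polymer with $d\ge2$ and $\beta>0$.*

(a) *If $\beta\le\beta_c$, then $n^{-1}\mathbb EO_n\to0$.*

(b) *If $\beta>\beta_c$, then $\liminf_n n^{-1}\mathbb EO_n>0$, and both one-sided derivatives of $p$ at $\beta$ are strictly smaller than $\lambda'(\beta)$. Moreover,* (2.1)–(2.3) *hold.*

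Part (a) is the easy direction and is included to show that (b) is sharp.

Three questions are left open. We do not prove a converse to Theorem 2.1. We remove the average over $n$ only for the polymer overlap. And we do not decide whether a neighborhood of a single path suffices in (2.2).

Sections 3–6 prove Theorem 2.1 and Corollary 2.2, and Section 7 proves the other two theorems.

**3. Preliminaries for the proof.** We quote the following from Varadhan [23]; see also [16] for formula (3.1).

THEOREM V. *Assume* (E). *The laws of $X_n/n$ satisfy a large deviation principle under $P_0$ with rate function $I_a$. For $\mathbb P$-almost every $\omega$ they satisfy one under $P_0^\omega$ with a deterministic rate function $I_q$. Both functions are convex, and finite and continuous on $\{|\xi|\le1\}$. If $S$ is the support of the law of $\omega_0$, then*
$$e^{-I_q(0)}=\min_{\zeta\in\mathbb R^d}\ \max_{q\in S}\ \sum_{|e|=1}q(e)e^{\zeta\cdot e}.\tag{3.1}$$

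Until the proof of Theorem 2.1 is complete we assume (E) and (G). Write $I=I_q(\xi)$ and $Z(n,y)=P_0^\omega(X_n=y)$. Theorem V gives
$$n^{-1}\log Z(n,x_n)\to-I\ \text{ a.s. and in }L^1,\qquad n^{-1}\log\mathbb EZ(n,x_n)\to-I_a(\xi).\tag{3.2}$$
For the lower bounds, apply the large deviation principle at time $(1-\varepsilon)n$ and prescribe the remaining steps. This is possible because $|\xi|<1$, and each prescribed step has probability at least $\kappa$.

We now choose the direction of the levels. Let $\eta$ be a subgradient of $I_q$ at $\xi$, and let $\eta_0$ attain the minimum in (3.1). Put
$$\Lambda=\eta\cdot\xi-I=\sup_\zeta\{\eta\cdot\zeta-I_q(\zeta)\},\qquad\chi=\Lambda+I_q(0)\ge0,\qquad\theta=\eta-\eta_0 .$$
By (3.1) the weights $w_x(e)=\omega_x(e)e^{\eta_0\cdot e-\Lambda}$ satisfy
$$\sum_ew_x(e)\le e^{-\chi}.\tag{3.3}$$
Let $P_x^w$ be the law of the walk that jumps with probabilities $w$ and is killed with the remaining probability. Events concerning $X_t$ under $P_x^w$ include survival up to time $t$. On $n$-step paths from $0$ to $x_n$ the measures $P_0^w$ and $P_0^\omega$ are proportional, so
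$$\mu_n=P_0^w(\,\cdot\mid X_n=x_n).$$

LEMMA 3.1. *We have $\theta\cdot\xi>0$, and almost surely*
$$P_0^w(X_n=x_n)=e^{-n\theta\cdot\xi+o(n)},\qquad E_0^w[e^{\theta\cdot X_n}]=e^{o(n)}.\tag{3.4}$$
*If $I_q$ is not affine on $[0,\xi]$, then $\chi>0$.*

PROOF. The first formula follows from (3.2). The second follows from Varadhan's integral lemma, since its left side equals $e^{-n\Lambda}E_0^\omega[e^{\eta\cdot X_n}]$. By (3.2) again,
$$1\ge\mathbb EP_0^w(X_n=x_n)=\exp\{n(I-I_a(\xi)-\theta\cdot\xi)+o(n)\},$$
so $\theta\cdot\xi\ge I-I_a(\xi)>0$. If $\chi=0$, the affine minorant $\zeta\mapsto\eta\cdot\zeta-\Lambda$ touches $I_q$ at both $0$ and $\xi$. By convexity it then equals $I_q$ on the segment. $\square$

Set $b=\max_i|\theta_i|$, $\ell(x)=\theta\cdot x/b$ and $a=\ell(\xi)\in(0,1)$. One step changes the level by at most $1$, and there is a step $e_*$ with $\ell(e_*)=1$.

The next lemma is the source of the gain from a diffuse crossing point. Its proof is in the Appendix.

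LEMMA 3.2. *Let $(Y_x)_{x\in\mathbb Z^d}$ be positive and identically distributed, with $\mathbb EY_0^2+\mathbb E(\log Y_0)^2\le A$. Suppose $Y_x$ and $Y_y$ are independent when $|x-y|>r$. Let $\nu$ be a finitely supported probability vector. Then*
$$\mathbb E\log\sum_x\nu(x)Y_x\ge\mathbb E\log Y_0 .$$
*For each $\varepsilon>0$ there is a $\delta=\delta(\varepsilon,A,r,d)>0$ such that, if $\nu\{x:\nu(x)<\delta\}\ge\varepsilon$, then*
$$\mathbb E\log\sum_x\nu(x)Y_x\ge\log\mathbb EY_0+\log\varepsilon-1 .$$

**4. Bounds for the cost of crossing a slab.** Let $\Gamma(m,z)$ be the set of $m$-step paths $\gamma$ from $0$ to $z$ such that
$$0\le\ell(\gamma_t)\le\ell(z)-1\qquad\text{for }0\le t<m .$$
Let $Y(m,z)$ be its probability under $P_0^\omega$. Call $(m,z)$ *$C$-admissible* if $|z|\equiv m\pmod2$ and $|z-m\xi|\le C$.

PROPOSITION 4.1. *There is a $g>0$ with the following property. For all $C,\varepsilon>0$, all large $m$ and all $C$-admissible $(m,z)$, we have $Y(m,z)\ge\kappa^m$ and*
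$$\mathbb E\log Y(m,z)\ge-m(I+\varepsilon),\qquad\log\mathbb EY(m,z)\ge-m(I-g).\tag{4.1}$$

PROOF. We first show that $\Gamma(m,z)$ is nonempty and that, for some $c=c(\varepsilon)>0$ and all large $m$,
$$\mathbb P\big(Y(m,z)<e^{-m(I+\varepsilon)}\big)\le e^{-cm^2}.\tag{4.2}$$
These two facts give $Y(m,z)\ge\kappa^m$ and the first bound in (4.1).

Fix $\varepsilon\in(0,1/2)$. By (3.2), for large $t$ the point $y=x_t$ satisfies $\ell(y)>0$ and $\mathbb E\log Z(t,y)\ge-t(I+\varepsilon)$. Since $d\ge2$, there is a step $e'$ not parallel to $y$. Take an integer $h$ so large that the $t$-neighborhoods of the lines $ihe'+\mathbb Ry$, $i\in\mathbb Z$, are disjoint. Let $J=\lfloor(1-\varepsilon)m/t\rfloor$ and $s=\lfloor\varepsilon_1m\rfloor$, with $\varepsilon_1>0$ small. For $0\le i\le s/(2h)$ put $u_i=se_*+ihe'$, and define route $i$ in four stages:

1. Take $s$ steps $e_*$ and then $ih$ steps $e'$.
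2. Visit $u_i+y,\dots,u_i+Jy$ at successive intervals of $t$ steps.
3. Go to $z-se_*$ in $m-Jt-2s-ih$ steps, along a fixed path within bounded distance of the straight segment.
4. Take $s$ steps $e_*$.

Stage 3 has displacement $\varepsilon m\xi+O(m/t+s+t)$ and duration $\varepsilon m+O(s+t)$, and the parities agree. Since $|\xi|<1$, it is feasible if $t$ is large and $\varepsilon_1$ is small in terms of $\varepsilon$, and $m$ is then large. Since $a>0$, the same choices keep all levels in stages 2 and 3 between $s/4$ and $\ell(z)-s/2$. Thus every path that follows a route belongs to $\Gamma(m,z)$.

The quenched probability of route $i$ is at least $\kappa^{\varepsilon m+t}e^{S_i}$, where
$$S_i=\sum_{j<J}\log P^\omega_{u_i+jy}\big(X_t=u_i+(j+1)y\big).$$
The summands are bounded and have a finite range of dependence. Hoeffding's inequality, applied along residue classes of $j$, gives
$$\mathbb P\big(S_i<-Jt(I+2\varepsilon)\big)\le e^{-c'm}.$$
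The $S_i$ are independent, and there are order $m$ of them. This proves (4.2) after renaming $\varepsilon$.

For the second bound in (4.1), take $r=\lfloor am/4\rfloor$, $m_1=\lfloor(m-r)/2\rfloor$ and $m_2=m-r-m_1$. Concatenate a path in $\Gamma(m_1,x_{m_1})$, an arbitrary $r$-step path with displacement $x_r$, and a translate of a path in $\Gamma(m_2,z-x_{m_1}-x_r)$. The middle piece starts at a level between $3am/8-O(1)$ and $am/2+O(1)$, and it moves at most $am/4$ levels. So the concatenation lies in $\Gamma(m,z)$.

Apply (4.2) to the two outer pieces. The middle piece has quenched probability at most $1$, so
$$\mathbb EY(m,z)\ge e^{-(m-r)(I+\varepsilon)}\big(\mathbb EZ(r,x_r)-2e^{-c''m^2}\big).$$
By (3.2), with $\varepsilon$ small, we may take $g=a(I-I_a(\xi))/8$. $\square$

**5. Bound for the number of levels at which the walk backtracks.** Say that level $k$ is *$L$-clean* for an $n$-step path if $\sigma_k\le n$ and $\ell(X_t)\ge k$ for all $t$ with $\sigma_k+L\le t\le n$.

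PROPOSITION 5.1. *Let $\alpha>0$. For all large $L$, the following statements hold with $\mathbb E\mu_n$-probability tending to one as $n\to\infty$.*

(i) *At most $\alpha n$ of the levels $1\le k\le\ell(x_n)$ fail to be $L$-clean.*

(ii) *If $\chi>0$, all but $\alpha n$ of the times $t\le n$ are within $L$ of some $\sigma_k$ with $1\le k\le\ell(x_n)$.*

PROOF. We choose $\varepsilon>0$ small, then an integer $M$ large, and then $L$. Slab $j$ is the set $\{x:jM\le\ell(x)<(j+1)M\}$.

*Step 1. Good sites.* Let $W_x(t)=E_x^w[e^{\theta\cdot(X_t-x)}]$. Call $x$ *good* if $W_x(t)\le e^{\varepsilon M}$ for all $t\le M/\varepsilon$, and *bad* otherwise. For good $x$ and large $M$, Markov's inequality gives
$$P_x^w\big(\ell(X_t-x)\ge M-1\big)\le e^{-(b-2\varepsilon)M},\qquad t\le M/\varepsilon.\tag{5.1}$$

Tile $\mathbb Z^d$ by cubes of side $M$, and call a cube bad if it contains a bad site. The probability of this tends to zero as $M\to\infty$. Indeed, ellipticity gives $W_x(t+|x-y|)\ge c^{|x-y|}W_y(t)$. So it suffices to have
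$$\max_{t\le M+M/\varepsilon}W_x(t)\le e^{\varepsilon M/2}$$
at the points $x$ of a grid in the cube whose mesh is a small multiple of $M$. The number of these points is bounded, and (3.4) applies to each of them.

Whether a cube is bad depends only on the environment within distance $M/\varepsilon$ of it. An $n$-step path from $0$ meets a connected set of at most $3^d(n/M+1)$ cubes, and each cube meets at most $d+1$ slabs. By Lemma A.1 and (3.4), for large $M$ the following event has $\mathbb P$-probability tending to one:

- every $n$-step path from $0$ visits bad sites in at most $\varepsilon n/M$ slabs, and
- $P_0^w(X_n=x_n)\ge e^{-(ab+\varepsilon)n}$.

We work on this event.

*Step 2. Upcrossings.* An *upcrossing* of slab $j$ is a time interval $[s,t]$ such that $X_s,\dots,X_{t-1}$ lie in the slab, $\ell(X_t)\ge(j+1)M$, and either $s=0$ or $\ell(X_{s-1})<jM$. For $j\ge0$ the level increases by more than $M-1$ during an upcrossing. Distinct upcrossings have no step in common.

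Let $H=\lfloor\ell(x_n)/M\rfloor$. A path to $x_n$ has an upcrossing of each slab $0\le j<H$, and the first one ends at time $\sigma_{(j+1)M}$.

Call an upcrossing *regular* if it starts at a good site and lasts at most $M/\varepsilon$ steps. Among the first and second upcrossings of slabs $0,\dots,H-1$, at most $\varepsilon n/M$ are too long and at most $2\varepsilon n/M$ start at bad sites.

Fix $J\le2H$ deterministic time intervals with no step in common, and suppose they leave $T$ of the $n$ steps uncovered. By (3.3), (5.1) and the Markov property, the $P_0^w$-probability that the walk survives to time $n$ and all these intervals are regular upcrossings is at most
$$e^{-(b-2\varepsilon)MJ-\chi T}.\tag{5.2}$$
Such a family of intervals is determined by its sets of left and right endpoints. As $H\le n/M$, there are at most $e^{\varepsilon n}$ families when $M$ and $n$ are large.

Let $N_2$ be the number of slabs $0\le j<H$ with at least two upcrossings. Then at least $H+N_2-3\varepsilon n/M$ of the first and second upcrossings are regular. Summing (5.2) and dividing by $P_0^w(X_n=x_n)$, we get
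$$\mu_n\Big(N_2\ge\frac{\alpha n}{2M}\Big)\le\exp\big\{(ab+2\varepsilon)n-(b-2\varepsilon)(a+\alpha/2-3\varepsilon)n+O(M)\big\}.$$
This tends to zero if $\varepsilon$ is small.

Let $T_1$ be the number of steps outside the regular first upcrossings of these slabs. In the same way,
$$\mu_n(T_1\ge\alpha n/2)\le\exp\big\{(ab+2\varepsilon)n-(b-2\varepsilon)(a-3\varepsilon)n-\chi\alpha n/2+O(M)\big\}.$$
If $\chi>0$ this also tends to zero for small $\varepsilon$. That proves (ii) for $L\ge M/\varepsilon$.

*Step 3. Clean levels.* Suppose $1\le j<H$ and slab $j$ has only one upcrossing. After time $\sigma_{(j+1)M}$ the path cannot go below level $jM$, because it must still end at $x_n$. If in addition $\sigma_{(j+1)M}-\sigma_{(j-1)M}\le L$, then every level in $((j-1)M,jM]$ is $L$-clean. This last inequality fails for at most $2n/L$ values of $j$. So at most $MN_2+2Mn/L+2M$ levels are not $L$-clean, and (i) follows for large $L$. $\square$

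**6. Insertion of a slab.** Fix $L$, and define
$$Z_{n,k}=P_0^\omega(X_n=x_n,\ \text{level }k\text{ is }L\text{-clean}),\qquad F_k(n)=\mathbb E\log Z_{n,k}.$$
Let $\nu_{n,k}$ be the law of $X_{\sigma_k}$ under $P_0^\omega$ conditioned on the same event. We use these quantities for $n\ge n_k=\lceil k/a\rceil+C_1$, where $C_1$ is a large integer constant.

First we record some crude bounds. Since $|\xi|<1$, there is a $T_0$ such that $x_t$ can be joined to $x_{t+T}$ in $T$ steps whenever $T\ge T_0$. Chaining such pieces with $T<2T_0$ gives paths that stay within bounded distance of $t\xi$ at each time $t$. For these paths every level reached is $L$-clean, provided $L$ exceeds a fixed constant, which we assume. In particular $Z_{n,k}\ge\kappa^n$.

For large $k$, put $n'=\lfloor k/a\rfloor-C_1$. A path in $\Gamma(n',x_{n'})$ does not reach level $k$, and we can continue it to $x_n$ by such a chain. Hence $Z_{n,k}\ge\kappa^{n-n'}Y(n',x_{n'})$. By Proposition 4.1 and (3.2), for fixed $m$ and uniformly over $k$ with $n_k\le N$,
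$$\begin{aligned}F_k(n)&\ge-nI-o(N)&&\text{for }n_k\le n<n_k+m,\\ F_k(n)&\le-nI+o(N)&&\text{for }N<n\le N+m.\end{aligned}\tag{6.1}$$

PROPOSITION 6.1. *For all $\varepsilon,\varepsilon'>0$ there exist $m$ and $\delta>0$ such that, for all $k\ge1$ and $n\ge n_k$,*
$$F_k(n+m)-F_k(n)\ge-m(I+\varepsilon')+gm\,\mathbb P(B_{n,k}),\tag{6.2}$$
*where $B_{n,k}$ is the event that $\nu_{n,k}\{x:\nu_{n,k}(x)<\delta\}\ge\varepsilon$.*

PROOF. Let $z=x_{n+m}-x_n$. The pair $(m,z)$ is $C$-admissible with $C$ independent of $n$ and $m$. Take $m$ so large that $\ell(z)\ge L$. Let $\omega'$ be an independent copy of $\omega$, and set
$$\tilde\omega_x=\begin{cases}\omega_x,&\ell(x)<k,\\ \omega'_x,&k\le\ell(x)<k+\ell(z),\\ \omega_{x-z},&\ell(x)\ge k+\ell(z).\end{cases}$$
Then $\tilde\omega$ has law $\mathbb P$.

Take a path $\gamma$ counted in $Z_{n,k}$. Let $\sigma=\sigma_k(\gamma)$ and $x=\gamma_\sigma$, so that $k\le\ell(x)<k+1$. Take also $\gamma'\in\Gamma(m,z)$. Form a new path that follows $\gamma$ up to time $\sigma$, then $x+\gamma'$, and then the rest of $\gamma$ translated by $z$.

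The new path reaches $x_{n+m}$ at time $n+m$. It first reaches level $k$ at time $\sigma$. It never goes below level $k$ afterwards, because $\ell(z)\ge L$ and $k$ is $L$-clean for $\gamma$. So level $k$ is $L$-clean for the new path. Moreover, the new path determines $(\gamma,\gamma')$.

Consider its weight in $\tilde\omega$.

- The first $\sigma$ steps have their old weights.
- The inserted steps leave from sites with levels in $[k,k+\ell(z))$, so they use $\omega'$.
- Each of the next $L$ steps, or of all remaining steps if there are fewer, has at least $\kappa$ times its old weight.
- All later steps leave from translates of sites of level at least $k$, so they have their old weights.

Let $Y_x$ be the $P_x^{\omega'}$-probability of $x+\Gamma(m,z)$. Summing over $\gamma$ and $\gamma'$ gives
$$Z_{n+m,k}(\tilde\omega)\ge\kappa^L\,Z_{n,k}(\omega)\sum_x\nu_{n,k}(x)\,Y_x .\tag{6.3}$$

The field $(Y_x)$ is independent of $\omega$, takes values in $[\kappa^m,1]$, and has range of dependence $2m$. Take logarithms in (6.3), condition on $\omega$, and apply Lemma 3.2 and Proposition 4.1. The conditional mean of the logarithm of the sum is always at least $-m(I+\varepsilon'/2)$. On $B_{n,k}$ it is at least $-m(I-g)+\log\varepsilon-1$, if $\delta$ is small in terms of $m$ and $\varepsilon$. For large $m$ the constants $L\log\kappa$ and $\log\varepsilon-1$ are absorbed into $-m\varepsilon'$. This gives (6.2). $\square$

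PROOF OF THEOREM 2.1. (a) Let $\varepsilon>0$. Choose $L$ by Proposition 5.1 with $\alpha=\varepsilon$. Then choose $m$ and $\delta$ by Proposition 6.1 with $\varepsilon'=g\varepsilon$.

Sum (6.2) over $n_k\le n\le N$. The left side telescopes, and by (6.1) it is at most $-mI(N+1-n_k)+o(N)$. Therefore, uniformly in $k$,
$$\sum_{n=n_k}^N\mathbb P(B_{n,k})\le\varepsilon N+o(N).\tag{6.4}$$

We now remove the restriction on the paths. Let $c_{n,k}$ be the $\mu_n$-probability that level $k$ is not $L$-clean, and suppose $D_{n,k}(\varepsilon\delta)\ge\varepsilon+c_{n,k}$. Then $1-c_{n,k}\ge\varepsilon$, so $\nu_{n,k}\le\pi_{n,k}/\varepsilon$. The set $\{x:\pi_{n,k}(x)<\varepsilon\delta\}$ has $\nu_{n,k}$-mass at least $\varepsilon$, and $\nu_{n,k}(x)<\delta$ on it. So $B_{n,k}$ occurs. We have shown that
$$D_{n,k}(\varepsilon\delta)\le\varepsilon+c_{n,k}+\mathbf 1_{B_{n,k}},\qquad n\ge n_k.$$

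For each $n$, only $O(1)$ levels $k\le\ell(x_n)$ have $n<n_k$. By Proposition 5.1(i), $\sum_k\mathbb Ec_{n,k}\le\varepsilon n+o(n)$. Together with (6.4), this gives
$$\limsup_{N\to\infty}N^{-2}\sum_{n\le N}\sum_k\mathbb ED_{n,k}(\varepsilon\delta)\le3\varepsilon .$$
Treating $n\le\sqrt\varepsilon N$ separately, we obtain
$$\operatorname{Av}n^{-1}\sum_k\mathbb ED_{n,k}(\varepsilon\delta)\le4\sqrt\varepsilon .$$
Since $D_{n,k}(\cdot)$ is nondecreasing, (a) follows.

(b) The vectors $\pi_{n,k}$ for different $k$ have disjoint supports, and $p_n\ge\pi_{n,k}$. Thus
$$O_n\ge\sum_k\sum_x\pi_{n,k}(x)^2\ge\delta\sum_k\big(1-D_{n,k}(\delta)\big).\tag{6.5}$$
There are $an+O(1)$ levels. So (2.1) follows from (a) and Markov's inequality.

(c) By Lemma 3.1, $\chi>0$. Given $\alpha>0$, take $L$ from Proposition 5.1. Let $A_n$ be the set of sites within distance $L$ of some $x$ with $\max_k\pi_{n,k}(x)\ge\delta$. It depends only on $\omega$ and has at most $(2L+1)^dn/\delta$ elements.

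If $|t-\sigma_k|\le L$ and $\pi_{n,k}(X_{\sigma_k})\ge\delta$, then $X_t\in A_n$. Proposition 5.1(ii) therefore gives
$$\mathbb E\sum_{x\notin A_n}p_n(x)\le\alpha n+o(n)+(2L+1)\sum_k\mathbb ED_{n,k}(\delta).$$
Since $u(1-u)^K\le1/K$ on $[0,1]$, we have
$$U_{n,K}\le\frac{(2L+1)^dn}{\delta K}+\sum_{x\notin A_n}p_n(x).\tag{6.6}$$
Take expectations, divide by $n$ and apply $\operatorname{Av}$. Then let $K\to\infty$, $\delta\to0$ and $\alpha\to0$, in this order. $\square$

PROOF OF COROLLARY 2.2. Choose $e$ such that $\omega_0(e)$ is not constant. By Proposition 4 of [25], $I_a(e)<I_q(e)$, where $I_q(e)=-\mathbb E\log\omega_0(e)$.

Consider straight paths of $(1-s)n$ steps $e$, with a two-step excursion inserted at each of $sn/2$ distinct sites. Counting these paths gives, for small $s>0$,
$$I_q((1-s)e)\le(1-s)I_q(e)+Cs-\tfrac s2\log(1/s).$$
So $I_q$ is not affine on $[0,e]$. Equivalently, $2I_q(e/2)<I_q(0)+I_q(e)$. By continuity, this inequality and (G) persist when $e$ is replaced by any nearby $\xi$ with $|\xi|<1$. $\square$

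**7. Walks with a forbidden direction and directed polymers.** These walks do not backtrack, so we can insert the slab without restricting the paths.

PROOF OF THEOREM 2.3. Write $(1,\xi)=\sum_{z\in\mathcal R}\alpha_z(1,z)$ with all $\alpha_z>0$. Suppose $(t,y)$ belongs to the group generated by the vectors $(1,z)$, and $|y-t\xi|\le C$. Then $(t,y)-\sum_z\lfloor t\alpha_z\rfloor(1,z)$ is a bounded element of this group, hence an integer combination of the generators with bounded coefficients. So there is a $T=T(C)$ such that $y$ can be reached in $t$ steps whenever $t\ge T$.

It follows that, for such pairs $(t,y)$ and $T$ large enough,
$$Z(t,y)\ge\kappa^TZ(t-T,x_{t-T})\tag{7.1}$$
for all $t\ge T$. It also follows that $F(n)=\mathbb E\log Z(n,x_n)$ satisfies $F(n+n'+T)\ge F(n)+F(n')+T\log\kappa$. Thus $F(n)/n$ converges to a limit $-I=-I_q(\xi)$; compare [21].

Let $z_*\in\mathcal R$ maximize $\ell$, and put $r=\ell(z_*)$. Given $n$, $m$ and $1\le k\le\ell(x_n)$, let $z=x_{n+m}-x_n$ and define $\tilde\omega$ as in Section 6. At time $\sigma_k$ we insert any $m$-step path with displacement $z$ whose last step is $z_*$. Since $k\le\ell(X_{\sigma_k})<k+r$, all inserted steps leave from sites with levels in $[k,k+\ell(z))$. All other steps keep their weights. Hence
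$$F(n+m)-F(n)\ge\mathbb E\log\sum_x\pi_{n,k}(x)Y_x,\tag{7.2}$$
where $(Y_x)$ is stationary, has a finite range of dependence, is independent of $\omega$, and satisfies $Y_0\ge\kappa Z(m-1,z-z_*)(\omega')$.

By (7.1) and (G), there is a $g>0$ with the following property. For each $\varepsilon'>0$ there are arbitrarily large $m$ such that, for every $n$,
$$\mathbb E\log Y_0\ge-m(I+\varepsilon'/2),\qquad\log\mathbb EY_0\ge-m(I-g).$$
For large such $m$ and small $\delta$, Lemma 3.2 now gives
$$F(n+m)-F(n)\ge-m(I+\varepsilon')+gm\max_k\mathbb P\big(D_{n,k}(\delta)\ge\varepsilon\big).\tag{7.3}$$
Averaging over $n$ yields
$$\operatorname{Av}\max_k\mathbb ED_{n,k}(\delta)\le\varepsilon+\varepsilon'/g,$$
which proves (2.3).

A given site can be $X_{\sigma_k}$ for at most $r$ values of $k$. So (6.5) holds with an extra factor $1/r$, and (2.1) follows. If every step increases the level, then every $X_t$ with $t\ge1$ equals $X_{\sigma_k}$ for some $k$. The proof of (6.6), with $L=0$, then gives (2.2). $\square$

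PROOF OF THEOREM 2.4. *Step 1. Localization on average.* Let $\beta>\beta_c$ and $F(n)=\mathbb E\log Z_n$. Take $m$ even and $z=me_d$. Let $Y_x$ be the partition function of $m$-step paths from $x$ to $x+z$ in an independent environment. Inserting such paths at time $k$ gives (7.2) for every $k\le n$.

We have $\log\mathbb EY_0=m\lambda(\beta)-O(\log m)$. Also $m^{-1}\mathbb E\log Y_0\to p(\beta)$, because $p$ is the maximum of the point-to-point free energy, which is concave and symmetric [10, 21]. So (7.3) holds with $I=-p(\beta)$ and $g=(\lambda(\beta)-p(\beta))/2$. Now (2.1)–(2.3) follow as before.

These estimates are uniform over a compact interval $J\subset(\beta_c,\infty)$. Indeed, $\lambda-p$ is bounded below on $J$, the convex functions $m^{-1}\mathbb E\log Y_0$ converge uniformly on $J$, and for fixed $m$ the constant $A$ of Lemma 3.2 is bounded on $J$. By (6.5), there is then a $c_J>0$ such that
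$$\limsup_n n^{-1}\mathbb EO_n\ge c_J\qquad\text{for all }\beta\in J.\tag{7.4}$$

*Step 2. Overlap and the derivative.* Fix a site $x$ with $0\le\ell(x)<n$, and put $\zeta=e^{\beta V_x-\lambda(\beta)}$. Let $q\in[0,1]$ be the value that $p_n(x)$ would take if $\zeta$ were replaced by $1$. Then $q$ is independent of $V_x$, and
$$p_n(x)=\frac{q\zeta}{1-q+q\zeta}.$$
Since $\mathbb E[\zeta(\lambda'-V_x)]=0$, we find
$$\mathbb E[p_n(x)(\lambda'-V_x)\mid q]=q^2\varphi(q),\qquad\mathbb E[p_n(x)^2\mid q]=q^2\psi(q),$$
where, for deterministic $u\in[0,1]$,
$$\varphi(u)=\mathbb E\Big[\zeta(V_x-\lambda')\frac{\zeta-1}{1-u+u\zeta}\Big],\qquad\psi(u)=\mathbb E\Big[\frac{\zeta^2}{(1-u+u\zeta)^2}\Big].$$
Both functions are jointly continuous in $(u,\beta)$, and both are positive for $\beta>0$. For $\varphi$ this is because it is the covariance, under $\zeta\,d\mathbb P$, of $V_x$ and a strictly increasing function of $V_x$.

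Sum over $x$, and note that level $n$ contributes at most $1$ to $O_n$. This gives
$$c\,(\mathbb EO_n-1)\le n\lambda'(\beta)-\partial_\beta\mathbb E\log Z_n\le C\,\mathbb EO_n,\tag{7.5}$$
with positive constants that are uniform for $\beta$ in compact subsets of $(0,\infty)$.

*Step 3. Conclusion.* By convexity, every limit point of $n^{-1}\partial_\beta\mathbb E\log Z_n$ lies between the one-sided derivatives $p'_-(\beta)$ and $p'_+(\beta)$. If $0<\beta\le\beta_c$, then $p'_-(\beta)=\lambda'(\beta)$, and (7.5) proves (a).

If $\beta>\beta_c$, choose $J$ with $\beta$ in its interior. By (7.4) and (7.5), $p'_-\le\lambda'-c'$ throughout $J$ for some $c'>0$. Since $p'_+(\beta)\le p'_-(\beta')$ for every $\beta'>\beta$, we also have $p'_+(\beta)\le\lambda'(\beta)-c'$. The upper bound in (7.5) then gives $\liminf_n n^{-1}\mathbb EO_n\ge c'/C$. $\square$

## APPENDIX

**A.1. Averaging over a diffuse measure.**

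PROOF OF LEMMA 3.2. The first claim follows from the concavity of the logarithm.

For the second, let $\nu'$ be $\nu$ conditioned on $\{x:\nu(x)<\delta\}$, and put $S=\sum_x\nu'(x)Y_x/\mathbb EY_0$. Then
$$\sum_x\nu(x)Y_x\ge\varepsilon S\,\mathbb EY_0 .$$
We have $\nu'\le\delta/\varepsilon$ and $e^{-\sqrt A}\le\mathbb EY_0\le\sqrt A$. Hence $\mathbb ES=1$ and
$$\operatorname{Var}S\le Ae^{2\sqrt A}(2r+1)^d\delta/\varepsilon .$$

The function $\log^-u=\max(-\log u,0)$ is convex, so
$$\|\log^-S\|_2\le\|\log^-(Y_0/\mathbb EY_0)\|_2\le C(A).$$
By the Cauchy–Schwarz inequality,
$$\mathbb E\log S\ge-\log2-C(A)\,\mathbb P(S<1/2)^{1/2}.$$
By Chebyshev's inequality this is at least $-1$ for small $\delta$. $\square$

**A.2. A Peierls bound.**

LEMMA A.1. *For all $r,\rho>0$ there is a $q>0$ with the following property. Suppose each site of $\mathbb Z^d$ is marked with probability at most $q$, and the marks of sites at mutual distances greater than $r$ are jointly independent. Then, with probability tending to one as $N\to\infty$, no connected set that contains $0$ and has at most $N$ sites includes $\rho N$ marked sites.*

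PROOF. There are at most $C^N$ such connected sets, with $C=C(d)$, and each has at most $2^N$ subsets. A set of at least $\rho N$ sites contains at least $\rho N/(2r+1)^d$ sites at mutual distances greater than $r$. So the probability of the complementary event is at most
$$(2C)^Nq^{\rho N/(2r+1)^d},$$
which tends to zero for small $q$. $\square$
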